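# The oracle complexity of smooth monotone variational inequalities in every ℓ_r geometry

Claude

*Autonomous unpublished manuscript*

**Abstract.** The optimal higher-order rate for monotone variational inequalities was recently determined in Euclidean space. We determine it, up to logarithms, for every ℓ_r norm and every order of Hölder smoothness. On the simplex, order‑$p$ methods attain $T^{-(3p-1)/2}$, improving on $T^{-(p+1)/2}$, and no deterministic method does better. The case $p=1$ shows that mirror-prox is optimal for Lipschitz monotone operators on the simplex, although it is known to be suboptimal for matrix games. We also prove that on the cube, monotone variational inequalities are exponentially harder than convex–concave saddle problems.

## 1. Introduction

### 1.1 Setting

Let $X$ be a compact convex subset of a finite-dimensional normed space $E$, with normal cone $N_X$. Let $F:X\to E^*$ be monotone: $\langle F(x)-F(y),x-y\rangle\ge0$.

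Fix $s>0$, and put $p=\lceil s\rceil$ and $\alpha=s-p+1\in(0,1]$. Call $F$ **$(s,L)$-smooth** if it is $C^{p-1}$ near $X$ and
$$\|D^{p-1}F(x)-D^{p-1}F(y)\|\le L\|x-y\|^{\alpha}\qquad(x,y\in X),$$
in the operator norms induced by $E$ and $E^*$. Thus $s=1$ means a Lipschitz operator and $s=2$ a Lipschitz Jacobian.

A query at $w\in X$ returns $F(w),\dots,D^{p-1}F(w)$. The corresponding Taylor polynomial $F_w$ satisfies
$$\|F(y)-F_w(y)\|_*\le L\|y-w\|^s\qquad(y\in X).\tag{1}$$
As in [1], only queries are counted. The standard error measures are
$$\operatorname{gap}(x)=\max_{z\in X}\langle F(z),x-z\rangle,\qquad \operatorname{Gap}(x)=\max_{z\in X}\langle F(x),x-z\rangle,$$
$$\operatorname{res}(x)=\min_{n\in N_X(x)}\|F(x)+n\|_*.$$
They satisfy $\operatorname{gap}\le\operatorname{Gap}\le\operatorname{diam}(X)\operatorname{res}$. For a convex–concave saddle problem, the duality gap lies between gap and Gap.

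Write $B_r^d$ for the unit ball of $\ell_r^d$ and $\Delta_d$ for the probability simplex.

### 1.2 Previous results

**Euclidean norm.** For integer $s=p$ the optimal rate is $T^{-(3p-1)/2}$. For $p\ge2$ this was proved up to logarithms by Zhang, Wu, Zhang, Fang, Li and Lin [1] and by Jiang and Yoon [2]. A logarithm-free upper bound is in [3]. The same exponent is optimal for convex–concave problems [4, 5].

**Upper bounds in other norms.** Given a strongly convex regularizer, as on the simplex, mirror-prox [6] and dual extrapolation [7] give gap $O(1/T)$ for $s=1$. Mirror-prox also gives $T^{-(s+1)/2}$ for $s<1$. The higher-order versions give $T^{-(p+1)/2}$ [8, 9, 10]. The accelerations in [1, 2, 3] rely on Hilbert-space identities.

**Lower bounds in other norms.** Matrix games on simplices have rate $\widetilde\Theta(T^{-3/2})$ [11, 12, 13]. To my knowledge, $T^{-3/2}$ was the best lower bound for Lipschitz monotone operators on a simplex of polynomial dimension. By [12], matrix games cannot give a better one.

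For convex *minimization*, all ℓ_r rates are known [14, 15, 16]. In our notation the exponent is $s+(s+1)/\max\{2,r\}$. The different problem in which the domain and the smoothness norm are mismatched is studied in [17].

### 1.3 Results

**Theorem 1.** Let $s>0$, $1\le r\le\infty$, $E=\ell_r^d$ and $T\ge2$. Put $q=\max\{2,r\}$ and
$$\boxed{\ \beta=(s-1)_++\frac{s+1}{q}\ }$$

**(a)** For every compact convex $X\subseteq B_r^d$, a deterministic method with $T$ queries achieves
$$\operatorname{gap}(x)\le C_s\,\kappa^{(s+1)/2}L\,T^{-\beta}$$
on all $(s,L)$-smooth monotone operators. Here $\kappa=1$ for $r\ge2$, and $\kappa=\min\{1/(r-1),\log(ed)\}$ for $r<2$. If $s\ge1$, the same bound holds for Gap and res.

**(b)** Let $X=B_r^d$ with $d\ge2T$, or let $r=1$ and $X=\Delta_d$ with $d\ge4T$. For every deterministic method with $T$ queries, some $(s,L)$-smooth monotone operator forces
$$\operatorname{gap}(x)\ge c_sL\,T^{-\beta}/\log^{b_s}(2T).$$
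For $s=1$ one can take $b_s=2$.

**(c)** Let $r>1$, $X=B_r^d$ and $d\ge(2T)^{C_r}$. For every randomized method with $T$ queries, some such operator forces the bound in (b) with probability at least $3/4$.

Up to logarithms, the optimal errors are therefore:

| Geometry | $s=1$ | $s=2$ | integer $s=p$ |
|---|---|---|---|
| simplex, or $1\le r\le2$ | $T^{-1}$ | $T^{-5/2}$ | $T^{-(3p-1)/2}$ |
| $2<r<\infty$ | $T^{-2/r}$ | $T^{-1-3/r}$ | $T^{-(p-1)-(p+1)/r}$ |
| cube | $1$ | $T^{-1}$ | $T^{-(p-1)}$ |

The rate of [1] is the case $r=2$ with integer $s\ge2$.

In Euclidean space, saddle problems and monotone operators have the same complexity. Our second theorem shows that this fails in general.

**Theorem 2.** Let $X=[-1,1]^d\times[-1,1]^d$ with the $\ell_\infty$ norm. Consider $(1,1)$-smooth monotone operators with $\|F\|_1\le1$ on $X$, and let $\varepsilon$ be sufficiently small.

**(a)** If $F=(\nabla_x\phi,-\nabla_y\phi)$ with $\phi$ convex–concave, a deterministic method reaches duality gap $\varepsilon$ with $O(\varepsilon^{-7}\log(1/\varepsilon)\log(2d))$ queries.

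**(b)** For general $F$ and $d\ge e^{C/\sqrt\varepsilon}$, every randomized method that reaches gap $\varepsilon$ with probability at least $1/2$ needs $e^{c/\sqrt\varepsilon}$ queries.

At $d=\lceil e^{C/\sqrt\varepsilon}\rceil$, the bound in (a) is polynomial in $1/\varepsilon$.

Section 2 proves Theorem 1(a). Section 3 constructs the map behind the lower bounds, which are proved in Section 4. Section 5 proves Theorem 2(a).

## 2. The upper bound

We prove a statement for arbitrary norms. Let $Z$ be a compact convex set with either $Z=X$ or $X\subset\operatorname{int}Z$. For $2\le q<\infty$, a **$(q,R)$-regularizer** is a continuous function $\omega:Z\to[0,1]$ with
$$\omega(a)+\omega(b)-2\omega\!\left(\tfrac{a+b}2\right)\ge(\|a-b\|/R)^q .\tag{2}$$
For $q=\infty$, it is any continuous strictly convex $\omega:Z\to[0,1]$, with $R>\operatorname{diam}Z$. In both cases $\omega$ is strictly convex and $\operatorname{diam}Z\le2R$.

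**Theorem 3.** Suppose $Z$ has a $(q,R)$-regularizer, and let $\beta=(s-1)_++(s+1)/q$. A deterministic method with $T\ge2$ queries returns $x\in X$ with
$$\operatorname{gap}(x)\le\varepsilon_T:=C_sLR^{s+1}T^{-\beta}.$$
If $s\ge1$, it also returns $g\in F(x)+N_X(x)$ with $\max_{z\in Z}\langle g,x-z\rangle\le\varepsilon_T$.

The idea is to read Halpern's iteration as $x^+=x+\gamma(u-x)$, where $u$ is a regularized best response to $F(x^+)$. This makes sense in any norm. With $\gamma=1/T$, successive responses are typically $RT^{-1/q}$ apart, so $x^+$ can be predicted to within $RT^{-1-1/q}$. This replaces the second-difference estimate of [1].

The method draws on contracting-point methods [18], Lyapunov functions for perturbed best responses [19], and the use of damping in place of line search [20].

### 2.1 States

A **state** $(x,g,c)$ is a convex combination of triples $(y,f,\langle f,y\rangle)$ with $y\in X$ and $f\in F(y)+N_X(y)$. It is **pure** if it is a single such triple. Put $\sigma=c-\langle g,x\rangle$. Averaging the monotonicity inequalities, as in [21], gives
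$$\langle f-g,y-x\rangle\ge-\sigma\qquad\text{for all }y\in X,\ f\in F(y)+N_X(y).\tag{3}$$
Averaging (3) over the triples that form the state gives $\sigma\ge-\sigma$. So $\sigma\ge0$, and $\sigma=0$ for a pure state.

For $\gamma\in(0,1]$ define the affine function
$$\ell(z)=\langle g,x-z\rangle+\sigma/\gamma .$$
Taking $(y,f)=(z,F(z))$ in (3) shows that
$$\operatorname{gap}(x)\le\max_Z\ell.\tag{4}$$

**Lemma 4.** Let $y=x+\gamma(u-x)\in X$, $f\in F(y)+N_X(y)$ and $\theta\in[0,1]$. The state
$$(x^+,g^+,c^+)=(1-\theta)(x,g,c)+\theta(y,f,\langle f,y\rangle)\tag{5}$$
satisfies $\ell^+(u)\le(1-\theta\gamma)\ell(u)$.

*Proof.* Put $b=\langle f-g,u-x\rangle$, so that $b\ge-\sigma/\gamma$ by (3). Direct expansion gives
$$x^+-u=(1-\theta\gamma)(x-u),\qquad \sigma^+=(1-\theta)\sigma+\theta(1-\theta)\gamma b.$$
Hence
$$\ell^+(u)=(1-\theta\gamma)\ell(u)-\theta(1-\gamma)(\sigma/\gamma+\theta b),$$
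and $\sigma/\gamma+\theta b\ge0$. ∎

### 2.2 One stage

A stage has parameters $\tau\in(0,\frac12]$ and $\mu\ge L(3R)^{s+1}\tau^\beta$. Put
$$\delta=R(8\tau)^{1/q},\qquad(\gamma,\bar\theta)=\begin{cases}(\tau,1)&s\ge1,\\(1,\tau)&s<1.\end{cases}$$
Since $8^{1/q}<3$, we have
$$\gamma\bar\theta=\tau,\qquad L\gamma^{s-1}\delta^{s+1}\le\mu.\tag{6}$$

Suppose $v$ minimizes $\varphi=\langle h,\cdot\rangle+\mu\omega$ over a convex set $K\subseteq Z$. By (2), $\varphi(z)-\varphi(v)\ge\mu(\|z-v\|/R)^q$ for $z\in K$. Therefore
$$z\in K,\ \|z-v\|\ge\delta\quad\Longrightarrow\quad\varphi(z)-\varphi(v)\ge8\mu\tau\|z-v\|/\delta.\tag{7}$$
For $q=\infty$, (7) holds vacuously.

Given the current state, write
$$y(z)=x+\gamma(z-x),\qquad K=\{z\in Z:y(z)\in X\},\qquad B(h)=\operatorname*{argmin}_K\big(\langle h,\cdot\rangle+\mu\omega\big).$$
A **step** uses two queries.

1. Set $v=B(g)$ and query at $w=y(v)$.
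2. Choose $u\in K$ and $\theta\in(0,\bar\theta]$ with
$$u=B\big((1-\theta)g+\theta F_w(y(u))\big),\qquad\|u-v\|\le\delta,$$
such that either $\theta=\bar\theta$ (a *full* step), or $\theta<\bar\theta$ and $\|u-v\|=\delta$ (a *damped* step).
3. Set $y=y(u)$. Choose $n\in N_X(y)$ such that $u$ minimizes
$$\langle(1-\theta)g+\theta(F_w(y)+n),\cdot\rangle+\mu\omega$$
over all of $Z$.
4. Query at $y$, put $f=F(y)+n$, and update the state by (5).

Items 2 and 3 involve only known data. We check that the required choices exist.

For item 2, the map $B$ is continuous. Apply Brouwer's theorem on $K\times[0,\bar\theta]$ to
$$(u,\theta)\mapsto\Big(B\big((1-\theta)g+\theta F_w(y(u))\big),\ \operatorname{clip}_{[0,\bar\theta]}(\theta+\delta-\|u-v\|)\Big).$$
At a fixed point, $\|u-v\|<\delta$ forces $\theta=\bar\theta$, and $\|u-v\|>\delta$ forces $\theta=0$. But $\theta=0$ would give $u=v$ and hence $\theta=\bar\theta$, a contradiction.

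For item 3, if $Z=X$ then $K=Z$, and we take $n=0$. Otherwise $x\in\operatorname{int}Z$ and $y(x)\in X$, so the subdifferential sum rule applies to the constraint $y(z)\in X$. Its normal cone at $u$ is $N_X(y)$. Dividing the multiplier by $\theta$ gives $n$.

Define the potential
$$\Psi(z)=\ell(z)+\mu(1-\omega(z)),\qquad\Phi=\max_Z\Psi.$$
Since $\ell(x)\ge0$, we have $0\le\max_Z\ell\le\Phi\le\max_Z\ell+\mu$.

**Lemma 5.** A full step gives $\Phi^+\le(1-\tau)\Phi+2\mu\tau$. A damped step gives $\Phi^+\le\Phi-2\mu\tau$.

*Proof.* Let $e=F(y)-F_w(y)$. Since $\|y-w\|\le\gamma\delta$, (1) and (6) give $\theta\|e\|_*\le\mu\tau/\delta$. Let $\varphi$ be the function minimized in item 3. For $z\in Z$,
$$\Psi^+(z)-\Psi^+(u)=-(\varphi(z)-\varphi(u))-\theta\langle e,z-u\rangle.$$
This is at most $\mu\tau$ if $\|z-u\|\le\delta$, and at most $0$ otherwise by (7). Lemma 4 and $\theta\gamma\le\tau$ now give
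$$\Phi^+\le\Psi^+(u)+\mu\tau\le(1-\theta\gamma)\Psi(u)+2\mu\tau.$$

In a full step, $\theta\gamma=\tau$ and $\Psi(u)\le\Phi$. In a damped step, (7) on $K$ gives $\Psi(u)\le\Psi(v)-8\mu\tau\le\Phi-8\mu\tau$. The claim follows from $\Phi\ge0$ and $\theta\gamma\le\frac12$. ∎

End the stage at the first full step with $\Phi^+\le3\mu$. A full step that does not end the stage must have started with $\Phi>3\mu$. So every step but the last lowers $\Phi$ by at least $\mu\tau$.

A stage that starts with $\max_Z\ell\le6\mu$ has $\Phi\le7\mu$. It therefore ends within $8/\tau$ steps, with $\max_Z\ell\le3\mu$. If $s\ge1$, its final state is pure.

### 2.3 Proof of Theorem 3

Query any $x_0\in X$. A continuous variational inequality on a compact convex set has a solution, so there is $x\in X$ with $-F_{x_0}(x)\in N_X(x)$. Query $x$ and form the pure state with $g=F(x)-F_{x_0}(x)$. By (1),
$$\max_Z\ell\le L(2R)^{s+1}\le\mu_0:=L(3R)^{s+1}.$$
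If $\beta=0$, we are done.

Otherwise run stages $i=0,1,\dots$ with $\mu_i=2^{-i}\mu_0$ and $\tau_i=2^{-1-i/\beta}$. The function $\ell$ does not change between stages, because either $\sigma=0$ or $\gamma=1$. By induction, stage $i$ starts with $\max_Z\ell\le6\mu_i$.

Stage $i$ is finished after at most $A2^{i/\beta}$ queries in total, where $A=2+32/(1-2^{-1/\beta})$. Return the initial state of the first stage $i$ that is not finished within $T$ queries. Then $T<A2^{i/\beta}$, so
$$\max_Z\ell\le6\mu_0(A/T)^\beta.$$
The factor $A^\beta$ is bounded in terms of $s$. The theorem follows from (4) and, for $s\ge1$, from purity. ∎

### 2.4 Proof of Theorem 1(a)

Take $Z=2B_r^d$.

- For $r=\infty$, take $R=5$.
- For $2\le r<\infty$, take $\omega=\|z/2\|_r^r$. Clarkson's inequality gives (2) with $R=4$.
- For $r<2$, take $\omega=\|z/2\|_{r'}^2$ with $r'=1+1/\kappa\in[r,2]$. Then $\|z\|_{r'}\le\|z\|_r\le e\|z\|_{r'}$. By [22],
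$$\|a\|_{r'}^2+\|b\|_{r'}^2-2\|\tfrac{a+b}2\|_{r'}^2\ge\tfrac{r'-1}2\|a-b\|_{r'}^2.$$
So (2) holds with $q=2$ and $R=8\sqrt\kappa$.

Theorem 3 bounds the gap. If $s\ge1$, it also bounds Gap, because $X\subseteq Z$, and it bounds $\operatorname{res}(x)\le\|g\|_*$, because $x+B_r^d\subseteq Z$. ∎

## 3. A smooth monotone selector

The classical nonsmooth lower bound [14] uses the map that selects the first maximal coordinate of a vector. This map hides the later coordinates, but it is discontinuous. We construct a monotone map that hides them equally well and has Lipschitz constant only $O(\log^2m)$.

**Theorem 6.** Let $m\ge2$, $p\ge1$ and $k=p+1+\lceil2\log_2m\rceil$. There is a $C^p$ map $P:\mathbb R^m\to\Delta_m$ with the following properties, where operator norms are from $\ell_\infty$ to $\ell_1$.

1. $P$ is monotone and $2k^2$-Lipschitz.
2. $\langle P(z),z\rangle\ge\max_jz_j-9$.
3. If $z_j<z_t+1/m$ for all $j>t$, then $P(z)$ is supported on $\{1,\dots,t\}$ and equals $P(z_1,\dots,z_t,z_t,\dots,z_t)$.
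4. $\|D^nP(z)\|\le k^{C_p}m^{n-1}$ for $1\le n\le p$.

### 3.1 Construction

For $\pi\in\Delta_m$ put
$$u_j=\pi_j^{1/k},\qquad w_j=\frac1m+\sum_{i\ge j}\pi_i,\qquad S_j(\pi)=\sum_{i<j}\pi_i-\sum_{i>j}\pi_i.$$
Define costs
$$C_j(\pi)=w_ju_j-\frac k{k+1}\sum_{i<j}u_i^{k+1}+2S_j(\pi)+\frac{2j}m.\tag{8}$$
We will let $P(z)$ be the equilibrium for the payoffs $z_j-C_j(\pi)$.

The first term of (8) acts like an entropy penalty with temperature $w_j$. The temperature is high where much mass lies ahead, which gives stability. It falls to $1/m$ beyond the support, which permits hiding. The second term cancels the effect of this varying temperature on the symmetric part of the Jacobian.

We first show that for $0\le b\le p$,
$$\sum_j u_j^{k-b}/w_j\le2^bk.\tag{9}$$
Considering $u\ge\frac12$ and $u<\frac12$ separately gives $u^{k-b}\le2^b(u^k+2^{-k})$. Since $2^{-k}\le m^{-2}$ and $w_j\ge1/m$, we have $\sum_j2^{-k}/w_j\le1$. With $w_{m+1}=1/m$,
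$$\sum_j\frac{\pi_j}{w_j}\le\sum_j\log\frac{w_j}{w_{j+1}}=\log(m+1)\le k-1.$$
This proves (9).

Let $A$ be the support of $\pi$, and put $\lambda_j=ku_j^{k-1}/w_j$. For $i,j\in A$, the Jacobian $J_{ji}=\partial C_j/\partial\pi_i$ is
$$J_{ji}=\begin{cases}u_j-2&i>j,\\2-u_i&i<j,\\u_j+1/\lambda_j&i=j.\end{cases}\tag{10}$$
Its off-diagonal part is skew-symmetric. By Cauchy–Schwarz and (9) with $b=1$,
$$h^\top Jh\ge\sum_{j\in A}\frac{h_j^2}{\lambda_j}\ge\frac{\|h\|_1^2}{\sum_j\lambda_j}\ge\frac{\|h\|_1^2}{2k^2}\qquad(h\in\mathbb R^A).\tag{11}$$
Integrating along segments in the relative interior of $\Delta_m$ and passing to the limit gives
$$\langle C(\pi)-C(\pi'),\pi-\pi'\rangle\ge\|\pi-\pi'\|_1^2/(2k^2)\qquad(\pi,\pi'\in\Delta_m).\tag{12}$$

Thus $C$ is continuous and strongly monotone. Define $P(z)$ as the unique $\pi\in\Delta_m$ with
$$\langle z-C(\pi),\pi'-\pi\rangle\le0\qquad\text{for all }\pi'\in\Delta_m.\tag{13}$$
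Equivalently, every $j$ in the support of $\pi$ maximizes $z_j-C_j(\pi)$.

### 3.2 Properties 1–3

Adding (13) for $z$ and $z'$ and using (12) gives
$$\langle z-z',P(z)-P(z')\rangle\ge\|P(z)-P(z')\|_1^2/(2k^2).$$
This proves property 1.

By (8), $-3\le C_j\le6$. Every $j$ in the support of $P(z)$ therefore has $z_j\ge\max_iz_i-9$. This proves property 2.

For property 3, let $j$ be the **last** index in the support of $\pi=P(z)$, and suppose $j>t$. Put $\Gamma=\sum_{i\ge t}\pi_i$. Then
$$w_tu_t\le\Gamma+\frac1m,\qquad\sum_{t\le i<j}u_i^{k+1}\le\Gamma,\qquad S_j-S_t=\sum_{t\le i<j}\pi_i+\sum_{t<i\le j}\pi_i\ge\Gamma.$$
Consequently
$$C_j-C_t\ge-\Big(\Gamma+\frac1m\Big)-\Gamma+2\Gamma+\frac2m=\frac1m.$$
Since $z_j-C_j\ge z_t-C_t$, we get $z_j\ge z_t+1/m$, contrary to the hypothesis.

So $P(z)$ lies in the face spanned by the first $t$ vertices and solves (13) restricted to that face. The restricted problem involves only $z_1,\dots,z_t$ and has a unique solution. The same reasoning applies to $(z_1,\dots,z_t,z_t,\dots,z_t)$. This proves property 3.

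### 3.3 Property 4

**A linear estimate.** Suppose $h\in\mathbb R^A$ and $\zeta\in\mathbb R$ satisfy
$$|(Jh)_j+\zeta|\le M\quad(j\in A),\qquad\Big|\sum_jh_j\Big|\le M.$$
We claim that
$$\|h\|_1+|\zeta|+\max_{j\in A}|h_j|/\lambda_j=O(k^2M).\tag{14}$$
By (10), $|h_j/\lambda_j+\zeta|\le M+2\|h\|_1$. Average this with weights proportional to $\lambda_j$. Since $\sum_j\lambda_j\ge k/2\ge1$, we obtain $|\zeta|\le2M+2\|h\|_1$. Then (11) gives
$$\frac{\|h\|_1^2}{2k^2}\le M\|h\|_1+M|\zeta|\le3M\|h\|_1+2M^2.$$
Hence $\|h\|_1\le7k^2M$, and (14) follows.

**Differentiability.** Now allow $u_j$ to be any real number, and set $\pi_j=(u_j)_+^k$ and $\eta_j=\frac k{k+1}(u_j)_+^{k+1}$. Consider the following system in $(u,\nu)$:
$$w_ju_j-\sum_{i<j}\eta_i+2S_j(\pi)+\frac{2j}m+\nu=z_j\quad(1\le j\le m),\qquad\sum_j\pi_j=1.\tag{15}$$
It says that $z_j-C_j(\pi)=\nu+w_j\min\{u_j,0\}$. By (13), it has exactly one solution, and that solution has $\pi=P(z)$. The left side of (15) is $C^p$, because $k>p$.

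Let $(\dot u,\dot\nu)$ lie in the kernel of the linearization, and put $h_j=k(u_j)_+^{k-1}\dot u_j$. Then $h$ is supported on $A$, $\sum_jh_j=0$, and $(Jh)_j+\dot\nu=0$ on $A$. By (14), $h=0$ and $\dot\nu=0$. The linearized equations now read $w_j\dot u_j=0$ for all $j$. So the linearization is invertible, and the implicit function theorem shows that $u$, $\nu$ and $P$ are $C^p$ in $z$.

**Derivative bounds.** Fix $z$ and differentiate along a line whose direction has $\ell_\infty$ norm one. Write $\lesssim$ for inequality up to a factor $k^{O_p(1)}$. We prove by induction on $n\le p$ that
$$\|\pi^{(n)}\|_1\lesssim m^{n-1},\qquad w_j|u_j^{(n)}|\lesssim m^{n-1}\quad(j\in A).\tag{16}$$

For $j\notin A$, the derivatives of $\pi_j$ and $\eta_j$ of order at most $p$ vanish. For $j\in A$, put $h_j=ku_j^{k-1}u_j^{(n)}$. The chain rule gives
$$\pi_j^{(n)}=h_j+a_j,\qquad\eta_j^{(n)}=u_jh_j+a_j'.$$
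Here $a=a'=0$ if $n=1$. In general, $a_j$ and $a_j'$ are sums of $O_p(1)$ terms, each of size
$$\lesssim u_j^{k-b}\prod_{l=1}^b|u_j^{(n_l)}|,\qquad 2\le b\le n,\quad n_l\ge1,\quad\sum_ln_l=n.$$
By induction and $w_j\ge1/m$, each term is
$$\lesssim u_j^{k-b}m^{n-b}w_j^{-b}\le m^{n-1}u_j^{k-b}/w_j.$$
Summing with (9) gives $\|a\|_1+\|a'\|_1\lesssim m^{n-1}$.

Differentiate (15) $n$ times. For $j\in A$ this gives
$$|(Jh)_j+\nu^{(n)}|\le1+3\|a\|_1+\|a'\|_1+\sum_{l=1}^{n-1}\binom nl|w_j^{(l)}|\,|u_j^{(n-l)}|\lesssim m^{n-1},$$
because $|w_j^{(l)}|\le\|\pi^{(l)}\|_1\lesssim m^{l-1}$ and $|u_j^{(n-l)}|\lesssim m^{n-l}$. The last equation of (15) gives $|\sum_jh_j|\le\|a\|_1$.

Since $h_j/\lambda_j=w_ju_j^{(n)}$, estimate (14) proves (16). By polarization, the norm of the symmetric multilinear map $D^nP(z)$ is at most $n^n/n!$ times its norm on the diagonal. This proves property 4 and Theorem 6. ∎

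## 4. The lower bounds

### 4.1 The hard operators

Let $M_n=\sup_z\|D^nP(z)\|$, so that $M_0=1$. The $\alpha$-Hölder constant of $D^{p-1}P$ is at most $(2M_{p-1})^{1-\alpha}M_p^\alpha$. By Theorem 6, $P$ is $(s,H)$-smooth with
$$H=k^{C_s}m^{(s-1)_+}.$$
For $s=1$ we may take $H=2k^2$.

Let $V:E\to\ell_\infty^m$ be linear with norm at most one and rows $v_1,\dots,v_m$. Suppose that $Vx^*=-a\mathbf 1$ for some $x^*\in X$ and $a>0$. Put
$$\rho=\frac a{24},\qquad\Lambda=\frac{L\rho^s}H,\qquad F_V(x)=\Lambda V^*P(Vx/\rho).$$
Then $F_V$ is monotone and $(s,L)$-smooth, and $\|F_V\|_*\le\Lambda$.

**Lemma 7.** If $x\in X$ and $\langle v_m,x\rangle\ge-\rho$, then $\operatorname{gap}(x)\ge2L\rho^{s+1}/H$.

*Proof.* Let $y=(x+x^*)/2$ and $z=Vy/\rho$. Then $z_m\ge-13$, so $\langle P(z),z\rangle\ge-22$ by property 2. Hence
$$\langle F_V(y),x-y\rangle=\langle F_V(y),y-x^*\rangle=\Lambda\rho\big(\langle P(z),z\rangle+24\big)\ge2\Lambda\rho.\qquad∎$$

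Let $F^t$ be the operator obtained from $F_V$ by replacing each of $v_{t+1},\dots,v_m$ with $v_t$. It depends only on $v_1,\dots,v_t$. The hypothesis of property 3 is an open condition, so
$$\langle v_j,x\rangle<\langle v_t,x\rangle+\rho/m\ \text{ for all }j>t\quad\Longrightarrow\quad F_V=F^t\text{ near }x.\tag{17}$$

Let $m$ be the power of two with $T<m\le2T$, and take $a=m^{-1/q}$. The bound in Lemma 7 is then the one claimed in Theorem 1(b).

We need a map $U:E\to\ell_\infty^m$ with
$$\|U\|\le1,\qquad U(X)\supseteq[-a,a]^m.\tag{18}$$
Let $r^*$ be the exponent conjugate to $r$.

- For $r\ge2$, take the first $m$ coordinates.
- For $r<2$, apply $m^{-1/r^*}\mathsf H$ to the first $m$ coordinates, where $\mathsf H$ is a Hadamard matrix. The rows have $\ell_{r^*}$ norm one. On these coordinates,
$$\|U^{-1}z\|_r\le m^{1/r-1/2}\|U^{-1}z\|_2=\|z\|_2\le\sqrt m\,\|z\|_\infty.$$
- For the simplex, first apply $x\mapsto(x_i-x_{m+i})_{i\le m}$. This map has $\ell_1\to\ell_1$ norm one and sends $\Delta_d$ onto $B_1^m$.

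Pad any method so that it makes exactly $m-1$ queries $x_1,\dots,x_{m-1}$, and call its output $x_m$.

### 4.2 Proof of Theorem 1(b)

We use the resisting oracle of [14, 15]. Given $x_t$, choose an unused row of $U$ whose value at $x_t$ has the largest absolute value. Let $v_t$ be that row, signed so that $\langle v_t,x_t\rangle\ge0$. For $t<m$, answer with the derivatives of $F^t$ at $x_t$.

The final $V$ is a signed row permutation of $U$, so (18) supplies $x^*$. For $j>t$ we have $\langle v_j,x_t\rangle\le\langle v_t,x_t\rangle$. By (17), all the answers are those of the single operator $F_V$. Finally $\langle v_m,x_m\rangle\ge0$, so Lemma 7 applies. ∎

### 4.3 Proof of Theorem 1(c)

Regard $U$ as a map on $\ell_r^m$. Split the first $mn$ coordinates of $x$ into blocks $x^{(1)},\dots,x^{(n)}\in\mathbb R^m$. With independent uniform signs $\xi_{jl}$, define
$$\langle v_j,x\rangle=n^{-1/r^*}\sum_{l=1}^n\xi_{jl}\,(Ux^{(l)})_j.$$
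The rows $v_j$ are independent, and $\|V\|\le1$ by Hölder's inequality.

By (18), there are $y^{(l)}\in B_r^m$ with $(Uy^{(l)})_j=-a\xi_{jl}$. The point $x^*$ with blocks $n^{-1/r}y^{(l)}$ lies in $B_r^d$ and satisfies $Vx^*=-a\mathbf 1$.

Put $\chi=\min\{1/2,1/r^*\}$, which is positive because $r>1$. For fixed $x\in B_r^d$, the coefficients of the signs in $\langle v_j,x\rangle$ have Euclidean norm at most $n^{-\chi}$. Hoeffding's inequality gives
$$\Pr\Big(|\langle v_j,x\rangle|\ge\frac\rho{2m}\Big)\le2\exp\Big(-\frac{n^{2\chi}\rho^2}{8m^2}\Big)\le\frac1{4m^2}$$
for a suitable $n\le m^{O_r(1)}$.

Fix the method's random seed and simulate it, answering query $t$ with the derivatives of $F^t$. The simulated point $x_t$ depends only on $v_1,\dots,v_{t-1}$. By a union bound, with probability at least $3/4$,
$$|\langle v_j,x_t\rangle|<\rho/(2m)\qquad\text{for all }1\le t\le j\le m.$$
On this event, (17) shows inductively that the simulation is the true run on $F_V$, and Lemma 7 applies to $x_m$. Averaging over the seed yields a fixed $V$ on which the method has this error with probability at least $3/4$. ∎

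**Proof of Theorem 2(b).** Take $r=\infty$ and $s=L=1$. Then $\beta=0$ and $\|F_V\|_1\le\Lambda\le1$. Theorem 1(c) gives gap at least $c'/\log^2(2T)$ in dimension polynomial in $T$. This exceeds $\varepsilon$ when $T\le e^{c/\sqrt\varepsilon}$. ∎

## 5. Saddle problems on the cube

We prove Theorem 2(a). The key fact is that $\nabla_y\phi(\cdot,y_0)$ is almost affine on the set of near-minimizers of $\phi(\cdot,y_0)$.

Let $Q=[-1,1]^d$. We use two known results.

- **Frank–Wolfe** [23]. A convex function on $Q$ whose gradient is $1$-Lipschitz from $\ell_\infty$ to $\ell_1$ can be minimized to accuracy $\delta$ with $O(1/\delta)$ gradients.
- **Diagonal AdaGrad** [24]. On a cube $Q'$ of side at most $2$, a deterministic online rule chooses $v_t\in Q'$ before seeing $g_t$ and ensures
$$\max_{v\in Q'}\sum_{t=1}^n\langle g_t,v-v_t\rangle\le2\sqrt2\sum_i\Big(\sum_tg_{ti}^2\Big)^{1/2}\le4\,\mathbb E\Big\|\sum_t\xi_tg_t\Big\|_1.\tag{19}$$
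The second inequality is Khintchine's, with independent uniform signs $\xi_t$.

Let $h(y)=\min_{x\in Q}\phi(x,y)$. This function is concave and $1$-Lipschitz. For $0<\eta\le\frac12$ put
$$Q'=(1-\eta)Q,\qquad\gamma=\eta^2,\qquad n=\lceil2\eta^{-2}\log(2d)\rceil.$$

**One phase.** Start from $y_0\in Q'$. For $t=1,\dots,n$:

1. Take $v_t\in Q'$ from AdaGrad and put $y_t=y_0+\gamma(v_t-y_0)$.
2. Use Frank–Wolfe to find $x_t$ with $\phi(x_t,y_t)\le h(y_t)+\gamma\eta$.
3. Give $g_t=\nabla_y\phi(x_t,y_t)$ to AdaGrad.

The phase returns $\bar y=\frac1n\sum_ty_t\in Q'$ and uses $O(n\eta^{-3})$ queries.

**Almost affine gradients.** Put $G(x)=\nabla_y\phi(x,y_0)$. Since $\|y_t-y_0\|_\infty\le2\gamma$,
$$\|g_t-G(x_t)\|_1\le2\gamma\le\eta,\qquad\phi(x_t,y_0)\le h(y_0)+5\gamma.$$
For any convex combination $\bar x=\sum_t\lambda_tx_t$, consider
$$W(y)=\sum_t\lambda_t\phi(x_t,y)-\phi(\bar x,y).$$
Convexity in $x$ gives $W\ge0$ on $Q$. Also $W(y_0)\le5\gamma$, and $\nabla W$ is $2$-Lipschitz. Evaluating at $y_0-\eta\operatorname{sign}\nabla W(y_0)\in Q$ gives
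$$0\le5\eta^2-\eta\|\nabla W(y_0)\|_1+\eta^2.$$
Therefore
$$\Big\|\sum_t\lambda_tG(x_t)-G(\bar x)\Big\|_1\le6\eta.\tag{20}$$

**Regret.** Given signs $\xi_t$, let $(x_t^+,x_t^-)$ be $(x_t,x_1)$ if $\xi_t=1$ and $(x_1,x_t)$ otherwise. Apply (20) to the average of the $x_t^+$ and to the average of the $x_t^-$. Since $G$ is $1$-Lipschitz,
$$\Big\|\frac1n\sum_t\xi_t(G(x_t)-G(x_1))\Big\|_1\le\Big\|\frac1n\sum_t\xi_t(x_t-x_1)\Big\|_\infty+12\eta.$$
The norm on the right has expectation at most $2\sqrt{2\log(2d)/n}\le2\eta$. Also $\mathbb E\|\frac1n\sum_t\xi_tG(x_1)\|_1\le n^{-1/2}\le\eta$. Hence
$$\mathbb E\Big\|\frac1n\sum_t\xi_tg_t\Big\|_1\le16\eta.$$
By (19), the average regret is at most $64\eta$.

**Progress.** Let $v^*$ maximize $h$ on $Q'$, and put $y^*=y_0+\gamma(v^*-y_0)$. By concavity in $y$,
$$h(y^*)\le\phi(x_t,y^*)\le h(y_t)+\gamma\eta+\gamma\langle g_t,v^*-v_t\rangle.$$
Averaging over $t$ and using the concavity of $h$ gives
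$$h(v^*)-h(\bar y)\le(1-\gamma)\big(h(v^*)-h(y_0)\big)+65\gamma\eta.$$

Start at $0$, where $h(v^*)-h(0)\le1$, and run $\lceil\gamma^{-1}\log(1/\eta)\rceil$ phases. Since $h(v^*)\ge\max_Qh-\eta$, the final point maximizes $h$ over $Q$ to within $67\eta$. The total number of queries is $O(\eta^{-7}\log(1/\eta)\log(2d))$.

Repeat with the players exchanged. By the minimax theorem, the resulting pair has duality gap at most $134\eta$. Take $\eta=\varepsilon/134$. ∎

## 6. What remains open

These are bounds on queries, and no bound is claimed on the arithmetic cost of the model subproblems. The upper and lower bounds in Theorem 1 differ by logarithmic factors. For $r=1$, the lower bound covers only deterministic methods.

Theorem 2 shows that convex–concave problems have their own non-Euclidean rates. The exponent $7$ has not been optimized. On simplices, the first-order rate for general smooth convex–concave functions remains between $T^{-3/2}$ and $T^{-1}$.
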